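\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\sK}{\mathsf K}\newcommand{\sE}{\mathsf E}\newcommand{\sV}{\mathsf V}
\newcommand{\sJ}{\mathsf J}\newcommand{\sX}{\mathsf X}\newcommand{\sU}{\mathsf U}
\newcommand{\sW}{\mathsf W}\newcommand{\be}{\mathbf e}\newcommand{\bn}{\mathbf n}
\newcommand{\cT}{\mathcal T}\newcommand{\cD}{\mathcal D}

\title{The Entropy of the Decagonal Rectangle--Triangle Tiling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the formula $\frac12\big(\log\frac{5^5}{4^4}-2\sqrt5\log\frac{1+\sqrt5}2\big)$, predicted by de Gier and Nienhuis, for the entropy per vertex of the tenfold symmetric phase of random tilings by rectangles and triangles. We extend the nested Bethe equations by auxiliary unknowns and use residue computations to turn them into a boundary value problem on a cone. This problem determines the leading eigenvalue of the transfer matrix at finite size. It also obeys a maximum principle, so we can pass to the limit without any hypothesis on the condensation of Bethe roots.
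\end{abstract}

\section{Introduction}

\subsection{Description of the model}

The \emph{decagonal rectangle--triangle tiling} is a random tiling model of a planar quasicrystal. Let $\tau=(1+\sqrt5)/2$ and $e_j=\exp(i\pi(2j-1)/10)$ for $j\in\mathbb Z$, so that $e_{j+5}=-e_j$ and $e_3$ is vertical. We consider edge-to-edge tilings by translates of the following tiles.
\begin{itemize}
\item The isosceles triangles with vertices $0,e_{j-1},e_{j+1}$, which have ten orientations.
\item The rectangles spanned by $e_j$ and $e_{j+1}-e_{j-1}$, which have five orientations.
\end{itemize}
Let $\be_0,\dots,\be_4$ be the standard basis of $\mathbb Z^5$, and set $\be_{j+5}=-\be_j$. Replacing each $e_j$ by $\be_j$ lifts a tiling to a surface in $\mathbb R^5$. The \emph{phason strain} is the deviation of this surface from the plane spanned by $(\operatorname{Re}e_j)_{j=0}^4$ and $(\operatorname{Im}e_j)_{j=0}^4$. At zero strain the tile frequencies are tenfold symmetric. Each triangle then occurs $2/(5\tau^2)$ times per vertex and each rectangle $1/(5\tau^3)$ times.

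\subsection{Background and literature}

The random tiling theory of quasicrystals explains their symmetry by entropy \cite{Hen}, but few of its models have been solved. Widom \cite{Wid} found a Bethe Ansatz for the square--triangle tiling, and Kalugin \cite{Kal} extracted a closed formula from it. De Gier and Nienhuis then treated an octagonal model \cite{dGN96} and the decagonal model above \cite{dGN98}; see also \cite{Nie}. The decagonal model needs three nested families of Bethe roots. Its predicted entropy per vertex is
\begin{equation}\label{e:sigma}
\sigma=\tfrac12\Big(\log\frac{5^5}{4^4}-2\sqrt5\,\log\tau\Big)=0.17498\ldots
\end{equation}
The derivation in \cite{dGN98} assumes that the leading eigenvector is a particular Bethe vector, and that its roots condense on certain arcs in the complex plane. We know of no proof of \eqref{e:sigma}.

One step of our proof is in the spirit of Li and Saenz \cite{LS}. For the PushASEP on a ring, they enlarge the Bethe system until all roots solve one polynomial equation. They then exchange sums over roots for contour integrals around $0$ and $\infty$. In our model each of the three families solves one polynomial equation whose coefficients depend on the other families. We adjoin the unused roots of the third equation, together with a table of Toeplitz determinants. Contour deformations then show that all the remaining coupling is between neighbours in this table.

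We borrow from several sources. Identifying a leading eigenvector by continuation in a parameter goes back to Yang and Yang \cite{YY}; see \cite{Gan,BO} for rigorous work on the six-vertex model. Rietsch \cite{Rie} related Perron--Frobenius eigenvectors to positive Toeplitz minors for flag varieties. Our passage to the limit follows the approach of Barles and Souganidis \cite{BS} to monotone schemes. We solve the limiting equation in conformal coordinates, in the spirit of Kenyon and Prause \cite{KP}.

\subsection{New results}

As in \cite{dGN98}, we work on a cylinder. For positive integers $b,c,d,m$, consider the tilings with a period whose lift is
\[
\bn=(d,\ b+m,\ c+m,\ -m,\ -c)\in\mathbb Z^5 ,
\]
and write
\[
a=c+d,\qquad n=b+m,\qquad L=a+n .
\]
We call $(b,c,d,m)$ a \emph{sector}. A sequence of sectors is \emph{decagonal} if
\[
L\to\infty,\qquad (b,c,d,m)/L\to(\tau^{-2},\tau^{-3},\tau^{-2},0).
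\]
This says that the direction of $\bn$ tends to that of $(\operatorname{Re}e_j)_j$, so the strain along the circumference vanishes in the limit.

The function $H(x)=x_2+x_3+x_4$ on the lift vanishes on $\bn$. We will see that its level lines are closed curves around the cylinder. An \emph{annulus} is the part of a tiling between two integer level lines. Let $Z_N(\bn)$ count the annuli with at most $N$ vertices, up to translation. The \emph{entropy per vertex} is
\[
\sigma(\bn)=\limsup_{N\to\infty}N^{-1}\log Z_N(\bn).
\]

\begin{theorem}\label{t:main}
Along every decagonal sequence, $\sigma(\bn)$ converges to the constant $\sigma$ in \eqref{e:sigma}. For every $\kappa>0$, the same holds if one counts only the annuli whose tile frequencies are all within $\kappa$ of the tenfold symmetric values.
\end{theorem}

The proof rests on an exact description of the leading eigenvalue, valid in every sector and for general tile weights (Theorem~\ref{t:exact}).

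\begin{rem}
The first statement allows any strain along the axis of the cylinder, so the symmetric phase maximizes the entropy over those strains. It is also expected to maximize the entropy over strains along the circumference. We do not prove that.
\end{rem}

\subsection{Outline of the paper}

Section~\ref{s:prelim} sets up the transfer matrix and the Bethe Ansatz. Section~\ref{s:results} states the exact and asymptotic results on the leading eigenvalue and deduces Theorem~\ref{t:main}. The exact result is proved in Section~\ref{s:residues} and the asymptotic result in Section~\ref{s:asymptotics}. The appendices verify the Bethe eigenfunctions, locate the roots at small weights, and evaluate one integral.

\section{Preliminaries}\label{s:prelim}

\subsection{Definitions and notations}

Cut the rectangles with $j=2$ and $j=4$ along the diagonal on which $H$ is constant. Up to sign, every edge is now a \emph{letter}, with $H=0$, or a \emph{carrier}, with $H=1$. The letters are
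\[
\mathsf0=\be_1+\be_2-\be_3,\quad \mathsf1=\be_1,\quad \mathsf2=\be_0,\quad \mathsf3=\be_2-\be_4,\quad \mathsf4=\be_0+\be_3-\be_4 ,
\]
and the carriers are
\begin{gather*}
\sK=\be_2,\qquad \sE=\be_3,\qquad \sV=\be_4,\\
\sJ=\be_3-\be_1,\qquad \sX=\be_2-\be_0,\qquad \sU=\be_3+\be_0,\qquad \sW=\be_4+\be_1 .
\end{gather*}
Each piece has two carriers as sides. In the plane all letters point to the right, and in each piece the carriers point to the upper side of the letters. Hence $H$, extended affinely to each piece, increases strictly along vertical lines. Its integer level lines are therefore graphs, and they spell cyclic words in the letters. Between two consecutive level lines lies a \emph{row} of pieces. Conversely, rows with matching words stack without overlap, by the same monotonicity.

The form $x_0+x_1-x_4$ equals $2$ on the letter $\mathsf4$, equals $1$ on the other letters, and equals $L$ on $\bn$. We therefore place words on $\mathbb Z/L\mathbb Z$, with $\mathsf4$ occupying two sites. If a word contains the letter $\mathsf i$ exactly $N_i$ times, then
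\[
b=N_1+N_4,\qquad c=N_3+N_4,\qquad d=N_2+N_4,\qquad m=N_0-N_4 .
\]
In particular every word contains a $\mathsf0$, and its level line has $L-N_4$ vertices.

\subsection{Transfer matrix}

Traversed from left to right, a row is a closed walk on the carriers. It \emph{reads} its bottom word and \emph{writes} its top word. The triangles and half-rectangles give the steps
\begin{equation}\label{e:graph}
\sK\xrightarrow{\mathsf0}\sJ,\quad \sE\xrightarrow{\mathsf1}\sJ,\quad \sW\xrightarrow{\mathsf1}\sV,\quad \sK\xrightarrow{\mathsf2}\sX,\quad \sU\xrightarrow{\mathsf2}\sE,\quad \sK\xrightarrow{\mathsf3}\sV,\quad \sU\xrightarrow{\mathsf4}\sV .
\end{equation}
A step along an arrow reads its label, and a step against the arrow writes it. The uncut rectangles give three loops, each of which reads and writes the same letter: $\mathsf1$ at $\sX$, $\mathsf2$ at $\sW$, and $\mathsf3$ at $\sE$.

Fix $t,r,s>0$. Give weight $t$ to the loop at $\sX$ and to the step $\sV\to\sW$. Give weight $r$ to the loop at $\sW$, weight $ts$ to the step $\sV\to\sU$, and weight $1$ to all other steps. Let $T(w,w')$ be the total weight of the rows with bottom $w$ and top $w'$, and let $\Lambda(t,r,s)$ be the spectral radius of $T$ in the given sector.

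The exponent of $s$ counts the letters $\mathsf4$ on top, so it is at most $L/2$. Summing $e^{-y\cdot\#\text{vertices}}$ over stacks of rows shows that
\begin{equation}\label{e:root}
y=\sigma(\bn)\quad\text{is the unique root of}\quad \log\Lambda(1,1,e^y)-yL=0 .
\end{equation}
The left side has slope at most $-L/2$ in $y$. Every stack of rows extends to a tiling of the cylinder, by the next lemma and its image under a half-turn.

\begin{lemma}\label{l:successor}
Every word is the bottom of some row. If the word contains a $\mathsf4$, the row can be chosen so that its top has fewer letters $\mathsf4$.
\end{lemma}

\begin{proof}
We treat separately each stretch between consecutive letters $\mathsf0$. The walk must cross it from $\sJ$ to $\sK$.

Starting at $\sJ$ or $\sE$, it can read any word in $\mathsf1,\mathsf2,\mathsf3$ within $\{\sJ,\sE,\sU\}$ and finish at $\sU$. Starting at $\sV$, it can read any such word within $\{\sK,\sX,\sV,\sW\}$ and finish at $\sK$. The latter is also possible from $\sJ$, after reading the initial letters $\mathsf1$ through $\sE$. So nothing forces a $\mathsf4$ to be written before the first $\mathsf4$ of the stretch, after the last one, or in a stretch without any.

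Between two letters $\mathsf4$, the walk can return to $\sV$ after each letter until it meets a $\mathsf2$ or the next $\mathsf4$. It then steps to $\sU$ and stays in $\{\sJ,\sE,\sU\}$. This writes exactly one $\mathsf4$.
\end{proof}

\subsection{Bethe Ansatz and Bethe equations}

Introduce variables $\xi_1,\dots,\xi_a$, $\psi_1,\dots,\psi_b$, $\omega_1,\dots,\omega_c$, and set $g(x)=rx-s/x$. Take noncommuting symbols $\alpha_x,\beta_x$ for $x\in\mathbb Z$, and $\gamma$. Write $\mu_x=\alpha_x\gamma$.

Consider a monomial with $a$ symbols $\alpha$, $b$ symbols $\beta$ and $c$ symbols $\gamma$. Number the symbols of each kind from left to right. Let $x_p$ be the index of the $p$-th $\alpha$, and $y_q$ the index of the $q$-th $\beta$. The \emph{Bethe function} of the monomial is
\begin{equation}\label{e:F}
F=\operatorname{Alt}\Big[\prod_p\xi_p^{x_p}\prod_q\psi_q^{-y_q}\prod_{p\prec q}(\psi_q+t\xi_p)\prod_{k\prec p}\big(\omega_k+g(\xi_p)\big)\Big].
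\end{equation}
Here $p\prec q$ means that the $p$-th $\alpha$ precedes the $q$-th $\beta$, and $k\prec p$ means that the $k$-th $\gamma$ precedes the $p$-th $\alpha$. The operator $\operatorname{Alt}$ antisymmetrizes in each of the three families of variables. We extend $F$ linearly, with value zero on all other monomials.

To the letters $\mathsf0,\mathsf1,\mathsf2,\mathsf3,\mathsf4$ starting at site $x$ we attach, respectively,
\[
1,\qquad \beta_x,\qquad \alpha_x,\qquad \mu_x,\qquad \beta_x\alpha_x\mu_{x+1}.
\]
The ordered product of these factors defines $F$ on words. The \emph{Bethe equations} are
\begin{gather}
\psi_q^L=(-1)^{b-1}\prod_p(\psi_q+t\xi_p),\label{e:B1}\\
\prod_q(\psi_q+t\xi_p)=(-1)^{a-1}\xi_p^L\,C(\xi_p),\qquad C(x):=\prod_k\big(\omega_k+g(x)\big),\label{e:B2}\\
\prod_p\big(\omega_k+g(\xi_p)\big)=(-1)^{c-1}.\label{e:B3}
\end{gather}

\begin{proposition}\label{p:bethe}
Suppose that \eqref{e:B1}--\eqref{e:B3} hold and that $\prod\xi_p=\prod\psi_q=\Lambda\neq0$. Then $F$ is a well-defined function of cyclic words, and $TF=\Lambda F$.
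\end{proposition}

The proof is in Appendix~\ref{a:bethe}.

\subsection{Decoupled Bethe equations}

By \eqref{e:B3}, all the $\omega_k$ are roots of a single polynomial of degree $a$. When they are distinct, we adjoin its other $d$ roots, with a change of sign, as new unknowns:
\begin{equation}\label{e:aux}
\prod_p\big(\omega+g(\xi_p)\big)-(-1)^{c-1}=\prod_{k=1}^c(\omega-\omega_k)\prod_{l=1}^d(\omega+\tilde\omega_l).
\end{equation}
Put $\tilde C(x)=\prod_l(\tilde\omega_l-g(x))$. Setting $\omega=-g(\xi_p)$ in \eqref{e:aux} gives
\begin{equation}\label{e:CC}
C(\xi_p)\tilde C(\xi_p)=1 .
\end{equation}

At $t=r=s=0$ the system decouples completely. Let $\mathcal R(k,N)$ be the set of the $k$ numbers $\exp(i\pi(2p-k-1)/N)$, $1\le p\le k$. Then
\begin{equation}\label{e:free}
\{\xi_p\}=\mathcal R(a,L),\qquad \{\psi_q\}=\mathcal R(b,n),\qquad \{\omega_k\}=\mathcal R(c,a)
\end{equation}
is a solution. Appendix~\ref{a:roots} proves the following.

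\begin{proposition}\label{p:small}
For all sufficiently small $t,r,s>0$, the solution \eqref{e:free} deforms analytically to a solution of \eqref{e:B1}--\eqref{e:B3}. Each family is stable under complex conjugation, and $\prod\xi_p=\prod\psi_q=:\Lambda$. Every irreducible diagonal block of $T$ has spectral radius $\Lambda$.
\end{proposition}

\section{Results}\label{s:results}

\subsection{Exact formula for the leading eigenvalue}

We glue a graph $\cD$ from two pieces of the square lattice. The \emph{body} has vertices $(i,j)$ and the \emph{cap} has vertices $[i,k]$, where
\[
(i,j)\in\big([0,a]\times[0,n]\big)\cup\big([0,a+m]\times[0,b]\big),\qquad [i,k]\in[0,d]\times[0,c].
\]
Two adjacent sides of the cap are glued to the top of the body:
\[
[i,c]=(i,n)\quad(0\le i\le d),\qquad [d,k]=(a-k,n)\quad(0\le k\le c).
\]
Three squares meet at $o=(d,n)$, so $\cD$ lies on a flat cone of angle $3\pi/2$ with apex $o$. Put $O=(0,0)$ and $M=(a,b)$. The boundary consists of five straight sides,
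\[
M\xrightarrow{\ 1\ }[0,0]\xrightarrow{\ 2\ }O\xrightarrow{\ 3\ }(a+m,0)\xrightarrow{\ 4\ }(a+m,b)\xrightarrow{\ 5\ }M,
\]
of lengths $d+m$, $c+n$, $a+m$, $b$ and $m$. The corner $M$ is reflex and the other four are convex. We count $M$ as an interior vertex, together with all vertices off the boundary.

At an interior vertex $v\ne o$, a \emph{pair} is one of the two pairs of opposite neighbours. At $o$, it is any two of the three neighbours. For a pair $\pi=\{v',v''\}$ write $\Delta_\pi\varphi=\varphi(v')+\varphi(v'')-2\varphi(v)$.

The \emph{cone problem} asks for a function $\varphi$ on $\cD$ and a number $\Lambda>0$ such that
\begin{equation}\label{e:cone}
\sum_\pi e^{\Delta_\pi\varphi}=1\quad\text{at every interior vertex},
\end{equation}
$\varphi(O)=0$, and $\varphi$ is affine along side $k$ with slope $\varepsilon_k$, where
\begin{equation}\label{e:slopes}
\begin{aligned}
2\varepsilon_1&=-\log\Lambda-a\log r,\\
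2\varepsilon_2&=-\log\Lambda+a\log s,\\
2\varepsilon_3&=\log\Lambda+(d+n)\log r-(c+n)\log s,\\
2\varepsilon_4&=\log\Lambda-(a+m)\log r+m\log s+2m\log t,\\
2\varepsilon_5&=\log\Lambda-(d+m)\log r+(c+m)\log s-2b\log t .
\end{aligned}
\end{equation}
The increments around the boundary add up to zero. Let $\ell(v)$ be the distance from $O$ to $v$ along the boundary. It takes its maximum $L+m$ only at $M$. The boundary value at $v$ is $\frac12\ell(v)\log\Lambda$ plus a linear function of $\log t,\log r,\log s$.

\begin{lemma}\label{l:wellposed}
For all $t,r,s>0$ the cone problem has a unique solution, which is real-analytic in $(t,r,s)$.
\end{lemma}

\begin{proof}
Eliminate $\Lambda$, so that each boundary value becomes $\ell(v)\varphi(M)/(L+m)$ plus a given term. Then \eqref{e:cone} is a fixed point equation $\varphi=\mathfrak F(\varphi)$ for the interior values, with
\[
\mathfrak F(\varphi)(v)=\tfrac12\log\sum_\pi e^{\varphi(v')+\varphi(v'')}.
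\]
The Jacobian $P$ of $\mathfrak F$ lies in the compact set of matrices obtained by choosing a probability distribution on the pairs at each interior vertex.

No matrix in this set has eigenvalue $1$. Otherwise, take a fixed vector with positive maximum, and a maximizer $v$ that is farthest from $o$. At boundary vertices other than $M$ the value is smaller than the maximum. So some pair at $v$ consists of two interior maximizers. One of them is farther from $o$ than $v$, a contradiction.

Thus $(I-P)^{-1}$ is uniformly bounded. By Hadamard's global inverse function theorem, $\varphi\mapsto\varphi-\mathfrak F(\varphi)$ is a diffeomorphism. Analyticity follows from the implicit function theorem.
\end{proof}

\begin{theorem}\label{t:exact}
In every sector and for all $t,r,s>0$, the spectral radius $\Lambda(t,r,s)$ is the number $\Lambda$ determined by the cone problem. In particular, it is real-analytic.
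\end{theorem}

\begin{proof}
The irreducible blocks of $T$ do not depend on the positive weights, and the Perron root of each block is real-analytic. For small weights, each of these roots equals the $\Lambda$ of the cone problem, by Proposition~\ref{p:small} and Proposition~\ref{p:table} below. Lemma~\ref{l:wellposed} and analytic continuation extend the equality to all weights.
\end{proof}

\subsection{Asymptotic results}

\begin{theorem}\label{t:asymptotic}
Along every decagonal sequence, and for all $t,r,s>0$,
\begin{equation}\label{e:lower}
\liminf\frac{\log\Lambda(t,r,s)}L\ \ge\ \lambda_0:=\sigma+\tau^{-3}\log t+\tfrac12\tau^{-5}\big(\log r+\log s-\sigma\big).
\end{equation}
Moreover, $L^{-1}\log\Lambda(1,1,e^\sigma)\to\sigma$.
\end{theorem}

We prove this in Section~\ref{s:asymptotics}. We first deduce the main theorem from it.

\begin{proof}[Proof of Theorem~\ref{t:main}]
The first statement follows from \eqref{e:root}, the slope bound after it, and the last assertion of Theorem~\ref{t:asymptotic}. For the second statement only a lower bound is needed.

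\emph{Step 1 (Three counts determine all frequencies).}
Consider a stack of $k$ rows. Let $R_j$ be its number of rectangles of type $j$, and $T_j$ half its number of triangles with legs parallel to $e_{j-1},e_{j+1}$. Errors $O(1)$ refer to $k\to\infty$ in a fixed sector. The two opposite orientations of a triangle occur equally often up to $O(1)$, since they are the two ends of a chain of rectangles.

The exponents of $t,r,s$ in the weight of the stack are, up to $O(1)$,
\begin{equation}\label{e:counts}
R_1+T_0+R_4,\qquad R_0,\qquad R_4 .
\end{equation}
Let $\mathbf w$ be the lifted displacement from bottom to top, so that $H(\mathbf w)=k$. Comparing signed areas in the coordinate planes gives
\[
\sum_{j=0}^4T_j\,\be_{j-1}\wedge\be_{j+1}+\sum_{j=0}^4(R_j+R_{j+1})\,\be_j\wedge\be_{j+1}=\bn\wedge\mathbf w+O(1).
\]
So all ten counts are linear functions of $\mathbf w$ modulo $\bn$.

Take the limiting direction $\bn=(\tau,\tau,1,0,-1)$, and normalize $w_0=0$. Then
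\[
R_0+R_4=\tau w_4,\qquad R_0-R_4=\tau^2w_1-\tau w_2,\qquad R_0+R_1+T_0=\tau^2w_1+\tau w_4 .
\]
Hence $k$ and the counts \eqref{e:counts} determine $\mathbf w$ modulo $\bn$, and this remains true near the limiting direction.

At zero strain, $R_j=R$ and $T_j=2\tau R$ for all $j$. Also $kL=\sum T_j+\sum R_j+R_4=2\tau^5R$. The counts \eqref{e:counts} divided by $kL$ then equal
\[
f=(\tau^{-3},\tfrac12\tau^{-5},\tfrac12\tau^{-5}).
\]
So a long stack has nearly symmetric frequencies as soon as its three normalized counts are near $f$.

\emph{Step 2 (Tilting).}
For $y\in\mathbb R^3$ put $\lambda_L(y)=L^{-1}\log\Lambda(e^{y_1},e^{y_2},e^{\sigma+y_3})$. These functions are smooth and uniformly Lipschitz. By Theorem~\ref{t:asymptotic}, $\lambda_L(0)\to\sigma$, and $\lambda_L(y)\ge\sigma+y\cdot f-o(1)$ uniformly on the unit ball.

A minimizer $y_L$ of $\lambda_L(y)-y\cdot f+|y|^2$ on this ball therefore tends to $0$. Consequently $\lambda_L(y_L)\to\sigma$ and $\nabla\lambda_L(y_L)=f-2y_L\to f$.

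With the weights given by $y_L$, the stacks of $k$ rows have total weight $e^{kL\lambda_L(y_L)+o(k)}$. By Chernoff's bound, as $k\to\infty$, almost all of this weight is carried by stacks whose normalized counts are close to $\nabla\lambda_L(y_L)$. Letting first $k\to\infty$ and then $L\to\infty$, each such stack has weight $e^{kL(\sigma f_3+o(1))}$ and has $kL(1-f_3+o(1))$ vertices. Their number is thus $e^{kL(\sigma(1-f_3)+o(1))}$, as required.
\end{proof}

\section{Contour deformations and residues}\label{s:residues}

Throughout this section the weights are small, and the roots are those of Proposition~\ref{p:small}.

\begin{proposition}\label{p:table}
For all sufficiently small $t,r,s>0$, the cone problem has a solution with $\Lambda=\prod\xi_p$.
\end{proposition}

For a sequence $(z_k)_{k\in\mathbb Z}$ put $\cT_{i,j}(z)=\det[z_{j+p-q}]_{p,q=1}^i$, with $\cT_{0,j}=1$. A power series is identified with its sequence of coefficients. We use three standard facts.
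\begin{itemize}
\item[(T1)] (Desnanot--Jacobi.) $\cT_{i,j}^2=\cT_{i-1,j}\cT_{i+1,j}+\cT_{i,j-1}\cT_{i,j+1}$ for $i\ge1$.
\item[(T2)] (Jacobi--Trudi duality \cite[I.3]{Mac}.) Let $z,z^*$ be power series with constant term $1$ and $z(x)z^*(-x)=1+O(x^N)$. Then $\cT_{i,j}(z)=\cT_{j,i}(z^*)$ for $i,j\ge0$ with $i+j\le N$.
\item[(T3)] (Cauchy--Binet.) If $z_k=\sum_pw_px_p^k/\prod_{q\ne p}(1-x_q/x_p)$ for all the indices involved, then
\[
\cT_{i,j}(z)=\sum_{|I|=i}\ \prod_{p\in I}w_px_p^j\Big/\prod_{p\in I,\,q\notin I}(1-x_q/x_p).
\]
\end{itemize}
Define the power series
\[
h(x)=\frac{\prod_q(1+tx/\psi_q)}{\prod_p(1-x/\xi_p)},\qquad h^*(x)=\frac1{h(-x)},
\]
\[
u(y)=\frac{\prod_k(1+\omega_ky-rsy^2)}{\prod_p(1-r\xi_py)},\qquad v(y)=\frac{\prod_l(1+\tilde\omega_ly-rsy^2)}{\prod_p(1-sy/\xi_p)} .
\]
Substitute $\omega=-(1-rsy^2)/y$ in \eqref{e:aux}, and use $(1-r\xi y)(1+sy/\xi)=1-g(\xi)y-rsy^2$. This gives
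\begin{equation}\label{e:uv}
u(y)v(-y)=1+O(y^a).
\end{equation}
Set $w_p=\prod_q(1+t\xi_p/\psi_q)$. By partial fractions,
\[
h_k=\sum_p\frac{w_p\,\xi_p^{-k}}{\prod_{q\ne p}(1-\xi_p/\xi_q)}\qquad(k>b-a).
\]
We also need the sequence $\bar h_k=\sum_pw_p^{-1}\xi_p^k/\prod_{q\ne p}(1-\xi_q/\xi_p)$.

\subsection{From sums over roots to residues at $0$ and $\infty$}

\begin{lemma}\label{l:residues}
\begin{enumerate}
\item[(i)] $h^*_{a+m}=t^m$, and $h^*_k=0$ for $a+m<k<L$.
\item[(ii)] $h_k=r^{k-n}u_{n+c-k}$ for $b-a<k<n+d$, while $h_{n+d}=r^du_{c-d}-(-1)^ds^c/\Lambda$.
\item[(iii)] $\bar h_k=s^{k-n}v_{n+d-k}$ for $k<n+c$.
\end{enumerate}
\end{lemma}

\begin{proof}
All contour integrals below include the factor $1/2\pi i$.

For $k>a-b$, the coefficient $h^*_k$ is minus the sum of the residues of $h^*(x)x^{-k-1}$ at the points $\psi_q/t$. There, \eqref{e:B1} replaces the numerator of $h^*$ by $(-1)^{b-1}t^nx^L/\Lambda$. Hence, for $a-b<k<L$,
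\[
h^*_k=t^m\oint\frac{x^{L-k-1}\,dx}{\prod_q(x-\psi_q/t)}
\]
over a large circle. Since $L-b=a+m$, this proves (i).

Let $A(x)=\prod_p(x-\xi_p)$. Let $\Gamma$ be a large circle minus a small circle, both centred at $0$. By \eqref{e:B2} and \eqref{e:CC},
\[
w_p=(-1)^{a-1}\xi_p^LC(\xi_p)/\Lambda,\qquad w_p^{-1}=(-1)^{a-1}\Lambda\,\xi_p^{-L}\tilde C(\xi_p).
\]
Therefore
\[
h_k=\oint_\Gamma\frac{x^{L-k-1}C(x)}{A(x)}\,dx\quad(k>b-a),\qquad
\bar h_k=(-1)^{a-1}\Lambda\oint_\Gamma\frac{x^{k-n-1}\tilde C(x)}{A(x)}\,dx .
\]

Near $\infty$ we have $C/A=r^cx^{-d}u(1/(rx))$. So the large circle contributes $r^{k-n}u_{n+c-k}$ to $h_k$. Near $0$ we have $C/A\sim(-1)^ds^cx^{-c}/\Lambda$. So the small circle contributes nothing for $k<n+d$, and it contributes $-(-1)^ds^c/\Lambda$ for $k=n+d$. This proves (ii).

For $k<n+c$ the large circle does not contribute to $\bar h_k$. Near $0$ we have $\tilde C/A=(-1)^a\Lambda^{-1}(s/x)^dv(x/s)$, which gives (iii).
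\end{proof}

\subsection{From Toeplitz determinants to the cone problem}

\begin{proof}[Proof of Proposition~\ref{p:table}]
Put $D_{i,j}=\cT_{i,j}(h)=\cT_{j,i}(h^*)$ on the body and $G_{i,k}=\cT_{i,k}(u)$ on the cap.

\emph{Step 1 (Positivity).}
These numbers are real. As the weights tend to $0$, they converge to rectangular Schur polynomials in the roots \eqref{e:free}:
\[
D_{i,j}\to s_{(j^i)}(\xi^{-1})\quad(i\le a),\qquad t^{-jk}D_{a+k,j}\to s_{(k^j)}(\psi^{-1}),\qquad G_{i,k}\to s_{(i^k)}(\omega).
\]
The second limit holds because $t^{-k}h^*_{a+k}$ tends to the $k$-th complete symmetric polynomial in $\psi^{-1}$, for every $k\in\mathbb Z$. The three partitions fit in boxes of sizes $a\times n$, $b\times m$ and $c\times d$. So all the limits are positive, by Lemma~\ref{l:sines}.

\emph{Step 2 (Boundary values).}
Both tables equal $1$ when either index is $0$. By Lemma~\ref{l:residues}(i), $\cT_{j,a+m}(h^*)$ is triangular for $j\le b$. By \eqref{e:B1}, $\prod w_p=\Lambda^n$. Applying (T3) to $h$ with $i=a$, and to $h^*$ with $i=b$, we obtain
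\begin{equation}\label{e:edges}
D_{a+m,j}=t^{mj},\qquad D_{a,j}=\Lambda^{n-j}\quad(j\ge b),\qquad D_{a+k,b}=\Lambda^{m-k}t^{bk}.
\end{equation}

\emph{Step 3 (The two seams).}
By Lemma~\ref{l:residues}(ii),
\begin{equation}\label{e:left}
D_{i,j}=r^{i(j-n)}G_{i,n+c-j}\qquad(j\ge b,\ i+j\le n+d).
\end{equation}
Passing to complements in (T3) gives $D_{a-k,j}=D_{a,j}\cT_{k,j}(\bar h)$ for $j\ge b$. Now use Lemma~\ref{l:residues}(iii), then \eqref{e:uv} and (T2). We get
\begin{equation}\label{e:right}
D_{a-k,j}=\Lambda^{n-j}s^{k(j-n)}G_{n+d-j,k}\qquad(j\in\{n,n+1\},\ k+j\le n+c).
\end{equation}
With $j=n$, these identities show that $D$ and $G$ agree on the glued vertices. With $j=n+1$, they express the row of $D$ just above the body through the cap:
\[
D_{i,n+1}=r^iG_{i,c-1}\quad(i<d),\qquad D_{a-k,n+1}=\Lambda^{-1}s^kG_{d-1,k}\quad(k<c).
\]
So (T1) holds across both seams, with an extra factor $r^i$ or $\Lambda^{-1}s^k$ in the term that crosses the seam.

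\emph{Step 4 (The apex).}
Let $D'$ be the table of the sequence $r^{k-n}u_{n+c-k}$. It agrees with $D$ at $(d,n)$, $(d-1,n)$ and $(d,n-1)$. Also
\[
D'_{d,n+1}=r^dG_{d,c-1}=r^dD_{d+1,n}.
\]
The matrices defining $D'_{d+1,n}$ and $D_{d+1,n}$ differ only in the bottom left entry, whose cofactor is $(-1)^dD_{d,n-1}$. By Lemma~\ref{l:residues}(ii),
\[
D'_{d+1,n}=D_{d+1,n}+\Lambda^{-1}s^cD_{d,n-1}.
\]
Thus (T1) for $D'$ reads
\begin{equation}\label{e:apex}
D_{d,n}^2=D_{d-1,n}D_{d+1,n}+\Lambda^{-1}s^cD_{d-1,n}D_{d,n-1}+r^dD_{d,n-1}D_{d+1,n}.
\end{equation}

\emph{Step 5 (Removing the factors).}
Define
\begin{align*}
\varphi(i,j)&=\log D_{i,j}+\varepsilon_3i-\varepsilon_2j+\tfrac12ij\log(s/r),\\
\varphi[i,k]&=\log G_{i,k}-\varepsilon_1i-\varepsilon_2(n+c-k)-\tfrac12ik\log(rs).
\end{align*}
By \eqref{e:slopes}, the two added functions agree on the seams. They are affine along lattice lines within each piece. Their second difference across the seam is $i\log r$ at $(i,n)$, and it is $k\log s-\log\Lambda$ at $(a-k,n)$. The same values, with $i=d$ and $k=c$, apply to the two pairs at $o$ that contain $(d,n-1)$.

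Hence (T1), Step 3 and \eqref{e:apex} become \eqref{e:cone}. The boundary values in Step 2 become the slopes \eqref{e:slopes}.
\end{proof}

\section{Asymptotics}\label{s:asymptotics}

Along a decagonal sequence, $\cD/L$ converges to the closure of an open polygon $\Omega$ on the cone. This polygon is made of three rectangles meeting at $o$. Side 5 shrinks to a point, still called $M$, and sides 1 and 4 become collinear. We write $|Z|$ for the distance from $Z$ to $o$, and $x,y$ for local coordinates parallel to the lattice. From now on $\ell$ denotes the limit of $\ell/L$, so $\ell\le1$ on $\partial\Omega$ and $\ell(M)=1$.

\subsection{The continuum solution}

The limit of \eqref{e:cone} is
\begin{equation}\label{e:pde}
e^{\Phi_{xx}}+e^{\Phi_{yy}}=1 .
\end{equation}
The vanishing side 5 leaves behind a slit, which is a closed segment $S=[Z_0,M]$ with $Z_0$ strictly between $o$ and $M$.

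Call a function on $\overline\Omega$ \emph{admissible with slopes} $(\varepsilon_1,\dots,\varepsilon_5)$ if it has the following properties.
\begin{itemize}
\item It is continuous, it is smooth on $\Omega\setminus(S\cup\{o\})$, and its gradient tends to $0$ at $o$.
\item Its restriction to the open segment from $o$ to $M$ is $C^1$.
\item It vanishes at $O$, has slope $\varepsilon_k$ on side $k\le4$, and has slope $\varepsilon_5$ on $S$ directed away from $M$.
\end{itemize}

\begin{proposition}\label{p:continuum}
For a suitable $Z_0$ the following hold.
\begin{enumerate}
\item[(a)] There is an admissible solution $\Phi$ of \eqref{e:pde} with slopes $-(\sigma/\tau)\cos(k\pi/5)$. Both terms of \eqref{e:pde} tend to $\frac12$ at $o$. Take the $x$-axis along $S$. At every point of $S\setminus\{M\}$, the derivative $\Phi_x$ is continuous, $e^{\Phi_{xx}}\to1$, and any jump of $\Phi_y$ is downward.
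\item[(b)] Let $\varepsilon'\in\mathbb R^5$ be orthogonal to $(\cos\frac{k\pi}5)_k$ and $(\sin\frac{k\pi}5)_k$. There is an admissible $\Phi'$ with slopes $\varepsilon'$ and $e^{\Phi_{xx}}\Phi'_{xx}+e^{\Phi_{yy}}\Phi'_{yy}=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1 (A linear system).}
On the half-plane $z=\zeta+i\eta$, $\eta>0$, define
\[
\rho+i\theta=\log\tan\Big(\frac z2+\frac\pi4\Big),\qquad p=\cos^2\frac\theta2,\qquad \chi=\tfrac12\arg\cos z .
\]
Here $0<\theta<\pi$, and $\chi$ is continuous and vanishes on the imaginary axis. We have
\[
d\rho+i\,d\theta=\frac{dz}{\cos z},\qquad \cos\theta=\frac{\cos\zeta}{|\cos z|},\qquad \sin\theta=\frac{\sinh\eta}{|\cos z|}.
\]
For a complex function $f$, put $\Theta=e^{-i\chi}f\,dz$ and
\begin{equation}\label{e:dxdy}
dx=\cos\tfrac\theta2\,\operatorname{Re}\Theta,\qquad dy=\sin\tfrac\theta2\,\operatorname{Im}\Theta .
\end{equation}
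These forms are closed exactly when $2\,d\Theta=d\theta\wedge(\overline\Theta/\sin\theta-\Theta\cot\theta)$. Using $i\chi_{\bar z}=\frac14\tan\bar z$ and $\cos\zeta=\cos\bar z\cosh\eta-i\sin\bar z\sinh\eta$, this condition becomes
\begin{equation}\label{e:dirac}
4\sinh\eta\; f_{\bar z}=i\,(\bar f-f\cosh\eta).
\end{equation}

For $\nu>0$ and real $\vartheta$, a solution of \eqref{e:dirac} is
\[
f_{\nu,\vartheta}=P(\eta)\sin(\nu\zeta+\vartheta)+iQ(\eta)\cos(\nu\zeta+\vartheta),
\]
where $P(0)=1$, $Q(0)=0$ and
\[
(P\cosh\tfrac\eta2)'=\nu Q\cosh\tfrac\eta2,\qquad (Q\sinh\tfrac\eta2)'=\nu P\sinh\tfrac\eta2 .
\]
Successive approximation constructs $P,Q$ and shows that both are positive for $\eta>0$. Since $(P+Q)'\le(\nu-\frac12\tanh\frac\eta2)(P+Q)$, we have
\begin{equation}\label{e:growth}
|f_{\nu,\vartheta}|\le2e^{(\nu-1/2)\eta}.
\end{equation}

By \eqref{e:dxdy}, $dy=\tan\frac\theta2\,{*dx}$, where $*$ is the Hodge star. We also have $*d\rho=d\theta$ and $d\log p=-\tan\frac\theta2\,d\theta$. It follows that the forms
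\begin{equation}\label{e:dXdY}
dX=\log p\,dx-\rho\,dy,\qquad dY=-\rho\,dx+\log(1-p)\,dy
\end{equation}
are closed.

\emph{Step 2 (Boundary behaviour).}
We only use real linear combinations of the $f_{\nu,\vartheta}$ with $5\nu$ odd. For these, the shift $z\mapsto z+5\pi$ changes the signs of $f$ and $\rho$, exchanges $p$ and $1-p$, and multiplies $e^{-i\chi}$ by $i$. So it multiplies both $dx+i\,dy$ and $dX+i\,dY$ by $-i$. There is a unique choice of integration constants for which
\begin{equation}\label{e:holonomy}
Z=x+iy\quad\text{and}\quad X+iY\quad\text{are multiplied by $-i$ under }z\mapsto z+5\pi .
\end{equation}
The coefficients in \eqref{e:dxdy} and \eqref{e:dXdY} are locally bounded up to the real axis, apart from logarithmic singularities at the zeros of $\cos z$. Hence $x,y,X,Y$ extend continuously to $\eta=0$.

On the real interval $I_k=[(k-\frac12)\pi,(k+\frac12)\pi]$ we have $\chi=-k\pi/2$. Also $p=1$ there for even $k$, and $p=0$ for odd $k$. Thus $dZ=i^kf\,d\zeta$ on $I_k$. The component of $X+iY$ in the direction $i^k$ is a constant $\varepsilon_k$ on $I_k$.

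The component in the direction $i^{k+1}$ goes from $-\varepsilon_{k-1}$ to $\varepsilon_{k+1}$ along $I_k$, and its differential is $-\rho(\zeta-k\pi)f\,d\zeta$. Together with \eqref{e:holonomy}, this gives
\begin{equation}\label{e:recurrence}
\varepsilon_{k+1}+\varepsilon_{k-1}=-\int_{-\pi/2}^{\pi/2}\rho(\zeta)f(k\pi+\zeta)\,d\zeta,\qquad \varepsilon_{k+5}=-\varepsilon_k .
\end{equation}
These relations determine the $\varepsilon_k$. Indeed, a homogeneous solution has both $\varepsilon_{k+10}=-\varepsilon_k$ and $\varepsilon_{k+10}=\varepsilon_k$.

\emph{Step 3 (Proof of (a)).}
Take $f=Kf_{1/5,0}$ with $K=1/(5\cos\frac\pi{10})$. This function does not vanish for $\eta>0$, so $Z$ is an orientation-preserving local diffeomorphism. By \eqref{e:growth}, $Z$ and $X+iY$ have limits as $\eta\to\infty$. Both limits are $0$, by \eqref{e:holonomy}.

On the imaginary axis $dZ=-K\sqrt p\,Q\,d\eta$. So this axis is mapped monotonically onto a segment from $Z_0:=Z(0)>0$ to $0$. On the real axis $f=K\sin(\zeta/5)$. As $\zeta$ increases from $0$ to $\pi/2$, the point $Z$ moves right from $Z_0$ to a point $M$. Along $I_1,\dots,I_4$ it moves by
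\[
i\tau^{-2},\qquad -\tau^{-1},\qquad -i\tau^{-1},\qquad \tau^{-2}.
\]
By \eqref{e:holonomy} it is then at $-iZ(-\pi/2)=-iM$, which forces $M=\tau^{-3}$. Finally it moves to $-iZ_0$.

Consequently the boundary of the half-strip $0\le\zeta\le5\pi$, compactified at $\eta=\infty$, is mapped homeomorphically onto the polygon with vertices
\[
0,\quad \tau^{-3},\quad \tau^{-3}+i\tau^{-2},\quad \tau^{-2}(-1+i),\quad -\tau^{-2}-i\tau^{-3},\quad -i\tau^{-3}.
\]
By the degree formula, $Z$ maps the half-strip homeomorphically onto the closed region bounded by this polygon. That region is $\overline\Omega$ cut along the segment $oM$, with the cap in the first quadrant.

The form $X\,dx+Y\,dy$ is closed by \eqref{e:dXdY}. Its primitive $\Phi$ has a limit as $\eta\to\infty$, so it is $5\pi$-periodic. By \eqref{e:holonomy}, it is smooth across the segment from $o$ to $Z_0$. By \eqref{e:dXdY}, $e^{\Phi_{xx}}=p$ and $e^{\Phi_{yy}}=1-p$, and $p\to\frac12$ at $o$.

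The two sides of $S$ are the images of the two halves of $I_0$. On $I_0$ we have $p=1$ and $X=\varepsilon_0$. Thus $\Phi$ and $\Phi_x$ are continuous across $S$. Moreover,
\[
Y(\zeta)-Y(-\zeta)=-\int_{-\zeta}^{\zeta}\rho f\le0\qquad(0\le\zeta\le\pi/2),
\]
so the jump of $\Phi_y$ is downward.

By Appendix~\ref{a:integral}, the integral in \eqref{e:recurrence} equals $\sigma\cos(k\pi/5)$. Since $2\cos\frac\pi5=\tau$, we get $\varepsilon_k=-(\sigma/\tau)\cos(k\pi/5)$. Adding a constant so that $\Phi(O)=0$ completes the proof of (a).

\emph{Step 4 (Proof of (b)).}
Let $f'$ be either $f_{3/5,\vartheta}+\frac73f_{7/5,-\vartheta}$ or $f_{1,0}$, and mark the associated functions with primes. In both cases $\int_{I_k}f'\,d\zeta=0$ for every $k$. So $Z'$ has the same value at all endpoints of the $I_k$, and this value is $0$ by \eqref{e:holonomy}. Hence $y'=0$ on $I_k$ for even $k$, and $x'=0$ on $I_k$ for odd $k$.

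Define $\Phi'$ by the closed form
\[
d\Phi'=X'dx+Y'dy-x'dX-y'dY .
\]
Differentiating, with \eqref{e:dXdY} for both solutions, gives
\[
\operatorname{Hess}\Phi'=-(x'\partial_x+y'\partial_y)\operatorname{Hess}\Phi .
\]
Since $p+(1-p)$ is constant, it follows that $p\,\Phi'_{xx}+(1-p)\Phi'_{yy}=0$.

As $\eta\to\infty$, the forms $d\log p$, $d\log(1-p)$ and $d\rho$ are $O(e^{-\eta})$, while $Z'=O(e^{9\eta/10})$. So $\nabla\Phi'$ has a limit at $o$, which is $0$ by \eqref{e:holonomy}. As before, $\Phi'$ is $5\pi$-periodic and continuous up to the boundary.

On $I_k$ we have $x'dX+y'dY=0$, so $\Phi'$ has slope $\varepsilon'_k$ there. On the imaginary axis $\rho=0$, so $\Phi'_x=X'-x'\log p$, which tends to $\varepsilon'_0$ as $\eta\to0$. Thus $\Phi'$ is admissible once we normalize it at $O$.

For the first choice of $f'$, the integral in \eqref{e:recurrence} is
\[
\cos\Big(\frac{3k\pi}5+\vartheta\Big)\int_{-\pi/2}^{\pi/2}\rho(\zeta)\Big(\sin\frac{3\zeta}5+\frac73\sin\frac{7\zeta}5\Big)d\zeta .
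\]
For the second, it is $(-1)^k\int_{-\pi/2}^{\pi/2}\rho(\zeta)\sin\zeta\,d\zeta$. Both integrands are positive away from $0$. So the slopes are nonzero multiples of $\cos(3k\pi/5+\vartheta)$ and of $(-1)^k$, respectively. These vectors span the required subspace of $\mathbb R^5$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:asymptotic}}

Fix the weights, and let $\varphi$ solve the cone problem. Every word is the bottom of at least one row and of at most exponentially many, so $\log\Lambda=O(L)$. Pass to a subsequence along which
\[
L^{-1}\log\Lambda\to\lambda_0+2\delta .
\]
We must show that $\delta\ge0$, and that $\delta\le0$ when $(t,r,s)=(1,1,e^\sigma)$.

\paragraph{Step 1 (Boundary data).}
Let $\hat\varepsilon_k$ be the limit of $\varepsilon_k/L$ when $\log\Lambda$ is replaced by $L\lambda_0$ in \eqref{e:slopes}. At $(1,1,e^\sigma)$ one finds $\hat\varepsilon_k=-(\sigma/\tau)\cos(k\pi/5)$. For general weights, \eqref{e:slopes} gives
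\[
\sum_{k=1}^5\hat\varepsilon_k\cos\frac{k\pi}5=-\tau\Big(\lambda_0-\tau^{-3}\log t-\tfrac12\tau^{-5}\log(rs)\Big).
\]
By the definition of $\lambda_0$, this does not depend on the weights. Also $\sum\hat\varepsilon_k\sin(k\pi/5)=0$, because the limiting side lengths are proportional to $\sin(k\pi/5)$.

By Proposition~\ref{p:continuum} there is thus an admissible function $\hat\Phi=\Phi+\Phi'$ with slopes $\hat\varepsilon_k$. At $(1,1,e^\sigma)$ we take $\Phi'=0$. Convexity of the exponential gives $e^{\hat\Phi_{xx}}+e^{\hat\Phi_{yy}}\ge1$. On the boundary we have, uniformly,
\begin{equation}\label{e:bdry}
\varphi/L^2\to\hat\Phi+\delta\ell,\qquad \varepsilon_5/L\to\hat\varepsilon_5+\delta .
\end{equation}

\paragraph{Step 2 (Lower bound).}
Suppose that $\delta<0$. By \eqref{e:cone}, every $\Delta_\pi\varphi$ is negative. So $\varphi$ is concave along lattice lines, where a line that reaches $o$ may continue along either of the other two rays. In particular, $\varphi$ lies above the linear interpolation of its boundary values along each line.

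Also $\varphi+|v|^2$ has no interior maximum, since that would give $\sum_\pi e^{\Delta_\pi\varphi}\le3e^{-2}<1$. Hence $\varphi=O(L^2)$.

By concavity, a subsequence of $\varphi(L\,\cdot)/L^2$ converges locally uniformly on $\Omega$ to a function $\varphi_\infty$ that is concave along the same lines. Interpolating along lines perpendicular to the sides and using \eqref{e:bdry}, we get
\[
\liminf(\varphi_\infty-\hat\Phi)\ge\delta\quad\text{at }\partial\Omega .
\]

For $\kappa>0$, we claim that $\varphi_\infty-\hat\Phi-\kappa|Z|-\kappa|Z|^2$ has no local minimum in $\Omega$. There are three cases.
\begin{itemize}
\item At $o$, the one-sided derivatives along two rays sum to at most $-2\kappa$. So $o$ is not a local minimum.
\item At a point of $S$, restrict to the segment $oM$. There the function is a concave function minus a $C^1$ function, so its derivative exists and vanishes at a local minimum. But it is strictly concave in the direction of $M$, a contradiction.
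\item At any other point $Z_1$, adding $\frac\kappa2|Z-Z_1|^2$ makes the minimum strict. The corresponding lattice function then has local minima tending to $Z_1$. At these, \eqref{e:cone} gives $1\ge e^\kappa(e^{\hat\Phi_{xx}}+e^{\hat\Phi_{yy}})-o(1)\ge e^\kappa-o(1)$, a contradiction.
\end{itemize}
Letting $\kappa\to0$, we conclude that $\varphi_\infty\ge\hat\Phi+\delta$ on $\Omega$.

On the other hand, the lattice line $j=b$ passes through $M$ and contains side 5. By concavity, $\varphi(a-k,b)\le\varphi(M)+k\varepsilon_5$. Take a point of $S$ at distance $x>0$ from $M$. There, \eqref{e:bdry} gives
\[
\varphi_\infty\le\hat\Phi+\delta+x\delta<\hat\Phi+\delta .
\]
This contradiction proves \eqref{e:lower}.

\paragraph{Step 3 (Upper bound).}
Let $(t,r,s)=(1,1,e^\sigma)$, and suppose that $\delta>0$. For small $\kappa>0$ put
\[
\Psi(Z)=(1-\kappa)^{-2}\Phi\big((1-\kappa)Z\big)-\kappa|Z|-\kappa|Z|^2,\qquad \Psi_L(v)=L^2\Psi(v/L).
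\]
Since $(1-\kappa)\overline\Omega\subset\Omega$, the function $\Psi$ is defined on a neighbourhood of $\overline\Omega$ in the cone. We claim that for large $L$,
\begin{equation}\label{e:super}
\sum_\pi e^{\Delta_\pi\Psi_L}<1\quad\text{at every vertex of }\cD,
\end{equation}
where pairs are now taken in the lattice on the whole cone.

First let $v\ne o$. The second differences of the first term of $\Psi$ are at most averages of $\log p$ and $\log(1-p)$ over the two segments through the corresponding point. This uses Proposition~\ref{p:continuum}(a), including the sign of the jump across $S$. The function $p$ is continuous, also on $S$ and at $o$. The term $-\kappa|Z|$ is concave along lattice lines, and the last term contributes $-2\kappa$. So the sum in \eqref{e:super} is at most $e^{-2\kappa}(1+o(1))$, uniformly in $v$. At $v=o$, the term $-\kappa|Z|$ makes each $\Delta_\pi\Psi_L$ tend to $-\infty$. This proves the claim.

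By \eqref{e:cone} and \eqref{e:super}, $\varphi-\Psi_L$ has no maximum at an interior vertex. It has none inside a side either, since $\Delta_\pi\varphi=0>\Delta_\pi\Psi_L$ along the side. So the maximum is attained at one of the four convex corners.

By \eqref{e:bdry}, the values of $(\varphi-\Psi_L)/L^2$ at these corners are close to $\delta/\tau$, $0$, $\delta/\tau$ and $\delta$ when $\kappa$ is small and $L$ is large. The maximum is therefore at $(a+m,b)$.

Now take one step from this corner along side 5. The function $\varphi$ increases by $L(\hat\varepsilon_5+\delta+o(1))$. Since $(1-\kappa)M\in S$ and $\Phi_x$ is continuous there, $\Psi_L$ increases by $L(\hat\varepsilon_5+O(\kappa)+o(1))$. For small $\kappa$ this contradicts maximality. Hence $\delta\le0$, and the theorem is proved. \qed

\appendix

\section{Properties of Bethe eigenfunctions}\label{a:bethe}

We prove Proposition~\ref{p:bethe}.

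\emph{Periodicity.} In \eqref{e:F}, move the first symbol of a monomial to the end, and add $L$ to its index if it has one. For $\beta$, $\alpha$ and $\gamma$, this leaves $F$ unchanged by \eqref{e:B1}, \eqref{e:B2} and \eqref{e:B3}, respectively. Adding $1$ to all indices multiplies $F$ by $\prod\xi_p/\prod\psi_q=1$. So $F$ is well defined on cyclic words and is invariant under rotation. We may therefore assume that $w$ has a $\mathsf0$ at site $1$.

\emph{Local relations.} We identify two expressions if $F$ takes the same value on them after any multiplication on the left and on the right. From \eqref{e:F},
\begin{equation}\label{e:relations}
\begin{gathered}
\alpha_x^2=\beta_x^2=\alpha_x\mu_x=\mu_x^2=0,\qquad \mu_x\mu_y=-\mu_y\mu_x,\qquad \mu_x\alpha_x=r\,\alpha_x\mu_{x+1}+s\,\alpha_{x-1}\mu_x,\\
\alpha_x\beta_y=\beta_{y-1}\alpha_x+t\,\beta_y\alpha_{x+1},\qquad \mu_x\beta_y=\beta_{y-1}\mu_x+t\,\beta_y\mu_{x+1}.
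\end{gathered}
\end{equation}
For $\mu_x\mu_y$, the inner factor is $\omega_k+g(\xi_{p+1})$, and antisymmetrizing in $\omega_k,\omega_{k+1}$ removes the term $g$. For $\mu_x\alpha_x$, antisymmetrizing in $\xi_p,\xi_{p+1}$ removes the term $\omega_k$ instead.

Replacing every $\beta_y$ by $\beta_{y-1}$ multiplies $F$ by $\Lambda$. So it suffices to show that the shifted monomial of $w$ equals $\sum_{w'}T(w,w')$ times the monomial of $w'$.

\emph{The recursion.} A row with bottom $w$ starts and ends at $\sK$. Suppose that a letter of $w$ ends at site $k$. For each carrier, consider the partial walks that have read exactly the sites $1,\dots,k$ and are at that carrier. We use the name of the carrier for the weighted sum of the monomials that these walks have written. Let $\sE^\circ,\sW^\circ$ be the parts of $\sE,\sW$ in which the last step read a letter.

The writing steps in \eqref{e:graph} give
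\begin{gather*}
\sK=\sJ+\sX\alpha_k+\sV\mu_k,\qquad \sE=\sE^\circ+\sJ\beta_k,\qquad \sW=\sW^\circ+t\sV\beta_k,\\
\sU=\sE\alpha_{k+1}+ts\,\sV\beta_k\alpha_k\mu_{k+1}.
\end{gather*}
After the next letter is read, the nonzero values among $\sJ,\sX,\sV,\sE^\circ,\sW^\circ$ are as follows.
\[
\begin{array}{c|l}
\mathsf0&\sJ'=\sK\\
\mathsf1&\sJ'=\sE,\quad \sX'=t\sX\beta_k,\quad \sV'=\sW\\
\mathsf2&\sX'=\sK,\quad \sE^{\circ\prime}=\sU,\quad \sW^{\circ\prime}=r\sW\alpha_{k+1}\\
\mathsf3&\sV'=\sK,\quad \sE^{\circ\prime}=\sE\mu_{k+1}\\
\mathsf4&\sV'=\sU
\end{array}
\]
We prove three statements by induction on the letters.
\begin{enumerate}
\item[(I)] $\sK$ is the shifted monomial of the sites $1,\dots,k$.
\item[(II)] $\sX\beta_{k-1}\alpha_k+\sV\beta_{k-1}\mu_k=\sE^\circ+\sW^\circ\mu_{k+1}$.
\item[(III)] $\sW\beta_k$ is a sum of terms ending in $\alpha_{k+1}$.
\end{enumerate}
They hold at $k=1$, where $\sJ=1$ and the other four values vanish.

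Assume that they hold at $k$. By \eqref{e:relations}, (II) gives
\begin{equation}\label{e:Kb}
\sK\beta_k=\sE+t\sX\beta_k\alpha_{k+1}+\sW\mu_{k+1}.
\end{equation}
Multiply on the right by $\alpha_{k+1}$, and use $\sW^\circ\alpha_k=0$. This gives
\begin{equation}\label{e:Kba}
\sK\beta_k\alpha_{k+1}=\sU+r\sW\alpha_{k+1}\mu_{k+2}.
\end{equation}
Statement (III) gives
\begin{equation}\label{e:Wab}
\sW\alpha_{k+1}\beta_{k+1}=t\sW\beta_{k+1}\alpha_{k+2}.
\end{equation}

Statement (I) for the next letter is immediate for $\mathsf0,\mathsf2,\mathsf3$. For $\mathsf1$ it is \eqref{e:Kb}. For $\mathsf4$ it is \eqref{e:Kba} multiplied on the right by $\mu_{k+2}$.

Statement (III) is trivial unless the letter is $\mathsf2$, and then it is \eqref{e:Wab}.

Statement (II) is trivial for $\mathsf0$. For $\mathsf1$ it says $\sW\beta_k\mu_{k+1}=0$, which follows from (III). For $\mathsf2$ it is \eqref{e:Kba}. For $\mathsf3$ it is \eqref{e:Kb} multiplied on the right by $\mu_{k+1}$. For $\mathsf4$ it says $\sU\beta_{k+1}\mu_{k+2}=0$. To see this, substitute for $\sU$ from \eqref{e:Kba}. Both resulting terms vanish:
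\begin{gather*}
\beta_k\alpha_{k+1}\beta_{k+1}\mu_{k+2}=0,\\
\sW\alpha_{k+1}\mu_{k+2}\beta_{k+1}\mu_{k+2}=-t\,\sW\alpha_{k+1}\beta_{k+1}\mu_{k+2}\mu_{k+3}=0,
\end{gather*}
the second by \eqref{e:Wab}.

Statement (I) at $k=L$ is the required identity. \qed

\section{Location of Bethe roots at small weights}\label{a:roots}

\begin{lemma}\label{l:sines}
Let $z_1,\dots,z_k$ be the elements of $\mathcal R(k,N)$, and let $x_1<\dots<x_k<x_1+N$ be integers. Then
\[
\det[z_p^{x_q}]=\prod_{q<q'}2i\sin\frac{\pi(x_{q'}-x_q)}N .
\]
In particular, $s_\lambda(z)=s_\lambda(z^{-1})>0$ for every partition $\lambda$ with at most $k$ rows and at most $N-k$ columns.
\end{lemma}

\begin{proof}
Up to a factor in each column, this is the Vandermonde determinant of the numbers $e^{2\pi ix_q/N}$. A Schur polynomial is a ratio of two such determinants.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:small}]
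At zero weights the equations are
\[
\psi_q^L=(-1)^{b-1}\psi_q^a,\qquad \omega_k^a=(-1)^{c-1},\qquad \prod\psi_q=(-1)^{a-1}\xi_p^L\prod\omega_k .
\]
Their Jacobian at \eqref{e:free} is triangular and invertible. So the solution deforms analytically and uniquely. By uniqueness, each family remains stable under conjugation.

Multiplying the equations together gives $(\prod\xi_p)^L=(\prod\psi_q)^L$. The two products are equal at zero weights, so they remain equal. Proposition~\ref{p:bethe} therefore applies. After division by a constant, $F$ is real.

Call a word \emph{regular} if it contains no $\mathsf4$. At zero weights, $F$ is a product of three determinants on such a word. The exponents in these determinants are as follows.
\begin{itemize}
\item The exponents of the $\xi_p$ are the positions of the letters $\mathsf2$ and $\mathsf3$.
\item The exponents of the $\psi_q^{-1}$ are the ranks of the letters $\mathsf1$ among the $n$ letters $\mathsf0$ and $\mathsf1$.
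\item The exponents of the $\omega_k$ count the letters $\mathsf2$ and $\mathsf3$ after each $\mathsf3$.
\end{itemize}
By Lemma~\ref{l:sines}, we can normalize $F$ so that it is positive on regular words for all small weights.

Split $T$ into blocks for regular and irregular words. The block $T_{ii}$ is $O(ts)$, while $\Lambda\to1$. Hence
\[
F_i=\sum_{k\ge0}\Lambda^{-k-1}T_{ii}^kT_{ir}F_r .
\]
By Lemma~\ref{l:successor} every word leads to a regular word. So $F$ is positive on all words.

Since $T$ has a positive eigenvector, each closed communicating class has spectral radius $\Lambda$, and every other class has a smaller one. A half-turn of the plane reverses the order of the rows. It preserves the weight of a closed sequence of rows, because the steps $\sV\to\sW$ and $\sV\to\sU$ occur in such a sequence as often as their reverses.

The half-turn maps a class that cannot be entered to a closed class with the same spectral radius. So each class that cannot be entered is itself closed. Every class is reachable from such a class, and therefore every class is closed.
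\end{proof}

\section{An integral computation}\label{a:integral}

Since $\rho$ is odd on $(-\pi/2,\pi/2)$, the value used in Proposition~\ref{p:continuum} follows from
\[
2K\int_0^{\pi/2}\rho(\zeta)\sin\frac\zeta5\,d\zeta=\sigma .
\]
Put $\theta_k=(2k+1)\pi/10$ and $s_k=\sin(k\pi/10)$. Substitute $\zeta=5x$ and integrate by parts. The left side becomes
\[
\frac2{\cos\theta_0}\int_0^{\theta_0}\frac{5(\cos x-\cos\theta_0)}{\cos5x}\,dx .
\]
Partial fractions in $\cos x$ give
\[
\frac{5(\cos x-\cos\theta_0)}{\cos5x}=\sum_{k=1}^4\frac{(-1)^k(\cos\theta_k-\cos\theta_0)\sin\theta_k}{\cos x-\cos\theta_k},
\qquad
\int_0^{\theta_0}\frac{\sin\theta_k\,dx}{\cos x-\cos\theta_k}=\log\frac{s_{k+1}}{s_k}.
\]
For $k=1,\dots,4$, the ratios $\cos\theta_k/\cos\theta_0$ are $\tau^{-1},0,-\tau^{-1},-1$. So the quantity equals
\[
2\Big(\tau^{-2}\log\frac{s_2}{s_1}-\log\frac{s_3}{s_2}+\tau\log\frac{s_4}{s_3}+2\log s_4\Big).
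\]
Finally, $2s_1=\tau^{-1}$, $2s_2=5^{1/4}\tau^{-1/2}$, $2s_3=\tau$ and $2s_4=5^{1/4}\tau^{1/2}$. The result is
\[
\tfrac52\log5-4\log2-\sqrt5\log\tau=\sigma .
\]

\end{document}
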